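\documentclass{siamart251216}
\usepackage{amssymb,mathtools}
\usepackage[mathscr]{euscript}
\newsiamremark{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dist}{dist}
\headers{Wave groups and breathers on a density jump}{}
\begin{document}
\title{Wave Groups of Permanent Form and Exact Breathers on a Density Jump}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct wave groups of permanent form for the full Euler equations of two stably stratified layers in a flat channel, with nonzero shear and no surface tension. They exist for all space and time, are periodic in time in the frame of the group velocity, and remain uniformly close to the envelope soliton of the nonlinear Schr\"odinger equation. Every focusing carrier outside a countable set generates such groups, with tails exponentially small in the amplitude. This includes Benjamin--Feir unstable water waves beneath an arbitrarily light wind. When the group velocity lies outside the interval between the two long-wave speeds, there are no tails and the solutions are exponentially localized breathers. Under an explicit bound on the shear, breathers exist at every such velocity, for every stable density ratio and all depths. The proof uses the Kelvin--Helmholtz cutoff, which closes the dispersion curve into the boundary of a compact convex set. Compactness leaves finitely many resonances, and convexity supplies a conserved flux that is definite on them.
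\end{abstract}
\begin{keywords}interfacial waves, density jump, breathers, modulating pulses, envelope solitons\end{keywords}
\begin{MSCcodes}35Q31, 35R35, 76B25, 76B55\end{MSCcodes}

\section{Problem and main conclusions}\label{sec_problem}
Two immiscible ideal fluids of different densities move under gravity, and their tangential velocities may differ at the interface. Weakly nonlinear theory predicts periodic trains, solitary waves and fronts on this interface. It also predicts localized wave groups, whose envelope travels at the group velocity while the crests pass through it at the phase velocity. Such a group is steady in no frame. Do the Euler equations have wave groups that keep their form forever? Can a group be truly localized, so that it is a breather?

Steady interfacial waves are by now understood well beyond small amplitude. Amick and Turner \cite{AT} constructed global families of solitary waves, and Chen, Walsh and Wheeler \cite{CWW} studied the extreme members of families of fronts. Fan, Mao and Wang \cite{FMW}, whose work was our starting point, obtained continua of periodic waves with a density jump beneath a free surface; these return to a laminar flow or approach horizontal stagnation. Modulations of a small periodic wave are formally governed by the nonlinear Schr\"odinger (NLS) equation. See Zakharov \cite{Zak} and Hasimoto and Ono \cite{HO} for one fluid, and Nayfeh and Saric \cite{NS} and Weissman \cite{Wei} for a sheared interface. Long-lived groups have been computed from the Euler equations by Zakharov and Dyachenko \cite{ZD} on deep water and by Nakayama and Lamb \cite{NL} in a layered fluid.

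For surface waves, Totz and Wu \cite{TW} and D\"ull, Schneider and Wayne \cite{DSW} justified the NLS approximation at amplitude \(\eps\) for times of order \(\eps^{-2}\). Groves and Schneider constructed permanent groups with small tails for semilinear wave equations \cite{GS01}; see also Lu \cite{Lu}. For quasilinear wave equations their solutions exist on long but finite intervals \cite{GS05,GS08}, as do those of \cite{DPS} in periodic media. The obstruction is that infinitely many harmonics of the group resonate with linear waves. The same resonances make true breathers rare in homogeneous media \cite{SK,Den,BMW,GGSZ}. They can be avoided on lattices \cite{MA} and in specially designed periodic media \cite{BCLS}.

We know of no earlier construction of permanent wave groups, with or without tails, for the Euler equations of surface or interfacial gravity waves over a flat bed. We give one for two layers with any nonzero shear that leaves the long waves stable. If the group velocity is supercritical, the groups are exact breathers.

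The proof has three ingredients. First, shear makes the evolution elliptic in space and time at high frequency. This is known from the theory of vortex sheets \cite{DR,KL,Wu}. Here it leaves only finitely many resonances and restores the derivative lost in the nonlinearity. Second, we remove the resonant poles with an entire filter and solve the remaining equation in a space of analytic functions. The error committed is exponentially small. The reduction to the NLS soliton is of the kind used for steady waves in \cite{Gro}, and the use of analyticity to estimate ripples goes back to work on generalized solitary waves \cite{Bea,Lom}. Finally, the resonant waves must remain small on the whole line, although there may be many of them and they carry energy in both directions. We prove that the dispersion curve bounds a convex set, and deduce that one combination of the energy and momentum fluxes is definite on all of them. This combination plays the part of the definite spatial Hamiltonian in \cite{GS01}. It gives the a priori bound in a degree argument, and no Diophantine condition is needed.

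\subsection{The streamfunction formulation}\label{subsec_formulation}

\begin{definition}\label{def_data}
Fix \(g>0\), depths \(d_\pm>0\), densities \(\rho_->\rho_+>0\) and background velocities \(U_\pm\). Put \(g_*=g(\rho_--\rho_+)\), \(\varsigma_-=1\) and \(\varsigma_+=-1\). Sums over \(i\) run over the two layers. We assume throughout that
\begin{equation}\label{eq_shear}
0<(U_+-U_-)^2<g_*\bigl(d_+/\rho_++d_-/\rho_-\bigr).
\end{equation}
\end{definition}
The upper bound is the condition that long linear waves propagate. The lower fluid occupies \(-d_-<y<\eta(x,t)\) and the upper fluid \(\eta(x,t)<y<d_+\). Each layer is irrotational, with velocity \((U_i+\psi_{i,y},-\psi_{i,x})\). On the interface set
\[
\gamma_i=\psi_{i,y}-\eta_x\psi_{i,x},\qquad
b_i=\tfrac12(\psi_{i,y}^2-\psi_{i,x}^2)-\eta_x\psi_{i,x}\psi_{i,y}.
\]
The unknowns are \(\eta\), \(\psi_\pm\) and a flux \(m(x,t)\). The equations are
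\begin{equation}\label{eq_euler}
\begin{gathered}
\Delta\psi_i=0,\qquad \psi_\pm|_{y=\pm d_\pm}=0,\qquad \psi_i|_{y=\eta}=m-U_i\eta,\\
\eta_t+m_x=0,\qquad
\sum_i\varsigma_i\rho_i\bigl((\partial_t+U_i\partial_x)\gamma_i+\partial_xb_i\bigr)+g_*\eta_x=0.
\end{gathered}
\end{equation}
The conditions involving \(m\) say that both fluids move with the interface. In each layer Bernoulli's law defines a pressure \(P_i\), up to a function of time, and
\[
-\partial_x(P_i|_{y=\eta})/\rho_i=(\partial_t+U_i\partial_x)\gamma_i+\partial_x(b_i+g\eta).
\]
The last equation in \eqref{eq_euler} therefore allows the two pressures to be matched. Every classical solution of \eqref{eq_euler} is a solution of the two-fluid Euler equations.

\subsection{Carriers and the focusing condition}\label{subsec_carriers}
Linear waves \(e^{\ii(kx-\omega t)}\) with \(k>0\) satisfy \(\mathscr D(k,\omega)=0\), where
\begin{equation}\label{eq_dispersion}
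\begin{aligned}
\mathscr D(k,\omega)&=\sum_i\rho_i(\omega-U_ik)^2\coth(kd_i)-g_*k=k\,\mathfrak d(k,\omega/k),\\
\mathfrak d(k,s)&=\sum_i\rho_i(s-U_i)^2k\coth(kd_i)-g_*.
\end{aligned}
\end{equation}
By \eqref{eq_shear}, the quadratic \(\mathfrak d(0,s)=\sum_i\rho_i(s-U_i)^2/d_i-g_*\) has two real zeros \(c_1<c_2\). These are the long-wave speeds. Write
\[
\mathcal K=\{(k,\omega):k>0,\ \mathscr D(k,\omega)\le0\}\cup\{(0,0)\}.
\]

\begin{definition}\label{def_carrier}
A \emph{carrier} is a point \((k_0,\omega_0)\) with \(k_0>0\), \(\mathscr D=0\) and \(\mathscr D_\omega\ne0\). With all derivatives taken at this point, set
\begin{equation}\label{eq_carrier}
c=-\frac{\mathscr D_k}{\mathscr D_\omega},\qquad
\Omega=\omega_0-ck_0,\qquad
\alpha=\frac{k_0}2(\partial_k+c\partial_\omega)^2\mathscr D,\qquad
\nu=\frac{\alpha}{k_0\mathscr D_\omega},
\end{equation}
and put \(\mathfrak n(k,\omega)=(\omega-ck)/\Omega\) and \(N_*=-\min_{\mathcal K}\mathfrak n\). The carrier is \emph{supercritical} if \(c\notin[c_1,c_2]\) and \emph{subcritical} if \(c_1<c<c_2\). It is \emph{admissible} if it is supercritical, or if it is subcritical and \(N_*\) is not an integer.
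\end{definition}
We show in \cref{subsec_convex} that \(\mathcal K\) is compact, that \(\Omega\ne0\) and \(\alpha>0\), and that all but countably many carriers are admissible.

\begin{definition}\label{def_Lambda}
At an admissible carrier write \(\sigma_i=\omega_0/k_0-U_i\) and \(C_i=\coth(k_0d_i)\). Define
\begin{equation}\label{eq_Lambda}
\begin{gathered}
\mathsf P=\sum_i\varsigma_i\rho_i\Bigl(\frac{2k_0C_i}{d_i}\sigma_i(c-U_i)+k_0^2\sigma_i^2(C_i^2-1)\Bigr),\qquad
\mathsf R=\sum_i\frac{\rho_i\sigma_i^2}{C_i},\\
\mathsf S=\sum_i\varsigma_i\rho_i\sigma_i^2(3C_i^2-1),\qquad
\mathsf W=\sum_i\rho_i\sigma_i^2C_i\Bigl(C_i^2-2+\frac{2C_i}{k_0d_i}\Bigr),\\
\Lambda=\frac{\mathsf P^2}{4\,\mathfrak d(0,c)}+\frac{k_0^3\mathsf S^2}{8\mathsf R}-\frac{k_0^3\mathsf W}2 .
\end{gathered}
\end{equation}
The carrier is \emph{focusing} if \(\Lambda>0\).
\end{definition}
This is the condition under which the associated NLS equation has a soliton.

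\subsection{Statement of the results}\label{subsec_results}

\begin{theorem}\label{thm_groups}
Let \((k_0,\omega_0)\) be an admissible focusing carrier. There are \(\eps_0,\mu,C>0\) such that, for every \(0<\eps<\eps_0\), problem \eqref{eq_euler} has a \(C^3\) solution defined for all \((x,t)\in\mathbb R^2\) with the following properties. It is invariant under \((x,t)\mapsto(-x,-t)\). At fixed \(\xi=x-ct\) it is periodic in \(t\), with period \(2\pi/|\Omega+\nu\eps^2|\). Its interface satisfies
\begin{equation}\label{eq_main}
\Bigl|\eta(x,t)-\frac{\eps}{k_0}\sqrt{\frac{2\alpha}{\Lambda}}\,\sech(\eps\xi)\cos\bigl(k_0x-(\omega_0+\nu\eps^2)t\bigr)\Bigr|
\le C\eps^2e^{-\eps|\xi|/2}+e^{-\mu/\eps}
\end{equation}
on \(\mathbb R^2\). The functions \(\eta,m,\psi_\pm\) and their derivatives up to order three are bounded by \(C\eps e^{-\eps|\xi|/2}+e^{-\mu/\eps}\).
\end{theorem}

\begin{theorem}\label{thm_breathers}
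If the carrier in \cref{thm_groups} is supercritical, both estimates hold without the term \(e^{-\mu/\eps}\). The solution is then an exponentially localized breather. If
\begin{equation}\label{eq_weak_shear}
0<(U_+-U_-)^2\le\frac{g_*}6\Bigl(\frac1{\rho_+}+\frac1{\rho_-}\Bigr)\min\{d_+,d_-\},
\end{equation}
then every \(c\notin[c_1,c_2]\) is the group velocity of exactly one carrier, and this carrier is focusing. Hence a one-parameter family of breathers travels at every such speed.
\end{theorem}
The breathers are not steady waves. They are localized about \(\xi=0\), and by \eqref{eq_main} the elevation at \(\xi=0\) changes sign in each period.

\begin{corollary}\label{cor_air}
Fix \(g,\rho_-,d_\pm\) and \(U_+\ne U_-\). Fix a compact interval of wave numbers at which small Stokes waves on water of depth \(d_-\) are Benjamin--Feir unstable, that is, \(kd_-\) exceeds the classical threshold \(\approx1.363\). For every sufficiently small \(\rho_+>0\), \cref{thm_groups} applies at all but countably many wave numbers in this interval, in both directions of propagation.
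\end{corollary}

\begin{remark}\label{rem_scope}
The constants are not uniform as \(\rho_+\to0\) or \(U_+-U_-\to0\). The results therefore do not cover a single fluid, or the free upper surface of \cite{FMW}, where infinitely many resonances remain. Supercritical carriers lie on the arc of the dispersion curve around the Kelvin--Helmholtz cutoff. We do not decide whether the subcritical tails are nonzero. We make no assertion of stability; the initial value problem is ill posed in Sobolev spaces \cite{KL}.
\end{remark}

\section{Dispersion geometry and periodic waves}\label{sec_dispersion}
A function that has frequency \(\Omega\) in the frame of speed \(c\) has its spectrum on the lines \(\mathfrak n\in\mathbb Z\). We locate the linear waves on these lines and then compute the cubic coefficient.

\subsection{The convex dispersion set and its resonances}\label{subsec_convex}

\begin{lemma}\label{lem_convex}
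The Hessian of \(\mathscr D\) is positive definite for \(k>0\), and \(\mathcal K\) is compact and strictly convex. The ray \(\omega=sk\), \(k>0\), meets \(\mathcal K\) if and only if \(c_1<s<c_2\). On such a ray \(\mathscr D\) has exactly one zero, at which its derivative along the ray is positive.
\end{lemma}
\begin{proof}
Put \(w_i=\omega-U_ik\) and \(T_i=\tanh(kd_i)\). The second derivative of \(w_i^2/T_i\) in the direction \((\dot k,\dot\omega)\) is
\[
\frac2{T_i}\Bigl(\dot w_i-\frac{w_iT_i'}{T_i}\dot k\Bigr)^2-\frac{w_i^2T_i''}{T_i^2}\dot k^2 .
\]
Here \(T_i''<0\), and \(w_+,w_-\) do not both vanish because \(U_+\ne U_-\). The Hessian of the sum is therefore positive definite. The function \(k\coth(kd)\) has positive derivative and increases from \(1/d\) to infinity. Hence \(\mathfrak d_k>0\) and \(\mathfrak d(k,s)\to\infty\), which proves the statements about rays. Strict convexity of \(\mathcal K\) follows. On \(\mathcal K\setminus\{0\}\) the slope \(s\) is bounded, and \(k\sum_i\rho_i(s-U_i)^2\le g_*\). The last sum has a positive minimum over \(s\), so \(\mathcal K\) is compact.
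\end{proof}

At a carrier the lemma gives \(\alpha>0\) and \(\Omega\mathscr D_\omega=k_0\mathscr D_k+\omega_0\mathscr D_\omega>0\). Thus \(\Omega\ne0\), and \(\mathfrak n\) is a positive multiple of the differential of \(\mathscr D\) at the carrier. Consequently
\begin{equation}\label{eq_support}
\mathfrak n\le1\ \text{on }\mathcal K,\quad\text{with equality only at }(k_0,\omega_0).
\end{equation}
Conversely, a nonzero point of \(\mathcal K\) at which \(\omega-ck\) is extremal is a carrier with group velocity \(c\). There is one such point if \(c\notin(c_1,c_2)\), and there are two otherwise. In the second case the maximum is positive, the minimum is negative, and both decrease strictly with \(c\). Their ratio is strictly monotone, so each value of \(N_*\) is taken by at most two subcritical carriers. Only countably many carriers fail to be admissible.

A \emph{resonant point} is a point other than the carrier with \(k>0\), \(\mathscr D=0\) and \(\mathfrak n\in\mathbb Z\).

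\begin{proposition}\label{prop_resonances}
A supercritical carrier has no resonant points. An admissible subcritical carrier has finitely many, all with \(\mathfrak n\le0\). In this case there is \(s_*\in\mathbb R\) such that
\begin{equation}\label{eq_signature}
(\omega-s_*k)(\mathscr D_k+c\mathscr D_\omega)
\end{equation}
is nonzero and has the same sign at all resonant points.
\end{proposition}
\begin{proof}
By \eqref{eq_support}, a resonant point has \(\mathfrak n\le0\). In the supercritical case the line \(\mathfrak n=0\) misses the connected set \(\mathcal K\setminus\{0\}\), so \(\mathfrak n>0\) on that set.

In the subcritical case \(N_*>0\). Let \((k_*,s_*k_*)\) minimize \(\mathfrak n\) on \(\mathcal K\). Then \(s_*\ne c\), and \(\mathscr D<0\) on the open segment from the origin to this point. An integer \(n\in[-N_*,0)\) satisfies \(n>-N_*\) by admissibility. The line \(\mathfrak n=n\) therefore meets the open segment, at a wave number \(k^\circ\). The strictly convex function \(k\mapsto\mathscr D(k,ck+n\Omega)\) is negative at \(k^\circ\). It has at most two zeros, and its derivative at a zero has the sign of \(k-k^\circ\). For \(n=0\), \cref{lem_convex} gives the same conclusion with \(k^\circ=0\). On each of these lines \(\omega-s_*k=(c-s_*)(k-k^\circ)\). Hence \eqref{eq_signature} has the sign of \(c-s_*\).
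\end{proof}

\subsection{The cubic coefficient}\label{subsec_cubic}
The cubic coefficient can be read from periodic waves that carry the mean flow of a group. We write \(\av\) for the average over the periodic variable.

\begin{lemma}\label{lem_stokes}
Fix an admissible carrier. Consider a family of even solutions of \eqref{eq_euler} that are \(2\pi\)-periodic functions of \(\theta=k_0x-\omega t\) and satisfy
\begin{equation}\label{eq_mean_conditions}
\av m=c\av\eta,\qquad
\av\Bigl(\sum_i\varsigma_i\rho_i\bigl((U_i-c)\gamma_i+b_i\bigr)+g_*\eta\Bigr)=0 .
\end{equation}
Suppose \(\eta=\eta_0+\eta_1\cos\theta+\eta_2\cos2\theta+O(\eta_1^3)\) in \(H^4\), where \(\eta_n\) are the cosine coefficients and \(\eta_0,\eta_2,\omega-\omega_0=O(\eta_1^2)\). Then
\(\mathfrak d(k_0,\omega/k_0)=\Lambda\eta_1^2+O(\eta_1^3)\).
\end{lemma}
\begin{proof}
In this proof write \(k=k_0\) and \(\sigma_i=\omega/k-U_i\). The kinematic conditions give
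\(\psi_i|_{y=\eta}=\sigma_i(\eta-\eta_0)+(c-U_i)\eta_0\).
For any small periodic \(\eta\), define harmonic functions \(\psi_i\) by these traces and the wall conditions. Put
\[
\mathcal E(\eta)=\av\Bigl(\sum_i\rho_i\int|\nabla\psi_i|^2\,dy-g_*\eta^2\Bigr).
\]
The variation of \(\av\int|\nabla\psi_i|^2dy\) is \(2\varsigma_i\av(\gamma_i\dot\psi_i-b_i\dot\eta)\), where \(\dot\psi_i\) is the variation of the trace. The dynamic condition and \eqref{eq_mean_conditions} thus say that our solutions are critical points of \(\mathcal E\). We expand \(\mathcal E\) to fourth order, counting \(\eta_0\) and \(\eta_2\) as second order. By translation invariance the higher harmonics do not contribute.

Consider the lower layer and drop its index. Let \(h=d+\eta_0\) be its mean depth. Let \(w\) be harmonic, equal to zero on the bed and to one on the interface. Then \(\av\int|\nabla w|^2dy=1/h'\), where \(h'\) is the conformal depth. Since \(\psi=\sigma(y+d)-(\sigma h-(c-U)\eta_0)w\),
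\begin{equation}\label{eq_layer_energy}
\av\int|\nabla\psi|^2dy=\frac{(c-U)^2\eta_0^2}h+\Bigl(\sigma-\frac{(c-U)\eta_0}h\Bigr)^2J,\qquad J=\frac{h(h-h')}{h'} .
\end{equation}
Take \(k=1\) for the moment. The conformal parametrization of the interface is
\[
x=v+\sum_{n\ge1}\beta_n\coth(nh')\sin nv,\qquad y+d=h'+\sum_{n\ge1}\beta_n\cos nv .
\]
We have \(h-h'=\frac12\sum_nn\coth(nh')\beta_n^2\) and \(\eta_n=-(\pi n)^{-1}\int_0^{2\pi}y_v\sin(nx)\,dv\) for \(n\ge1\). Put \(C=\coth h\) and \(C'=\coth2h=(C^2+1)/(2C)\). To the required order,
\begin{gather*}
\eta_1=\beta_1+(C+\tfrac12C')\beta_1\beta_2-\tfrac38C^2\beta_1^3,\qquad
\eta_2=\beta_2-\tfrac12C\beta_1^2,\\
\coth h'=C+(C^2-1)(h-h').
\end{gather*}
We eliminate \(\beta_1,\beta_2\) and restore \(k\), so that \(C=\coth kh\). This gives
\[
J=\frac{kC}2\eta_1^2+kC'\eta_2^2-\frac{k^2}4(3C^2-1)\eta_1^2\eta_2+\frac{k^3C}8\Bigl(C^2-2+\frac{2C}{kh}\Bigr)\eta_1^4+\cdots .
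\]
The upper layer is obtained by replacing \(\eta\) with \(-\eta\). Insert \(J\) in \eqref{eq_layer_energy}, expand in \(\eta_0\), and use \(g_*=\sum_i\rho_i\sigma_i^2kC_i+O(\eta_1^2)\) in the coefficient of \(\eta_2^2\). The result is
\[
\mathcal E=\tfrac12\mathfrak d(k,\omega/k)\eta_1^2+\mathfrak d(0,c)\eta_0^2+\tfrac12k\mathsf R\eta_2^2
-\tfrac12\mathsf P\eta_1^2\eta_0-\tfrac14k^2\mathsf S\eta_1^2\eta_2+\tfrac18k^3\mathsf W\eta_1^4+\cdots .
\]
Stationarity in \(\eta_0\) and \(\eta_2\) gives \(\eta_0=\mathsf P\eta_1^2/(4\mathfrak d(0,c))\) and \(\eta_2=k\mathsf S\eta_1^2/(4\mathsf R)\), up to \(O(\eta_1^3)\). Stationarity in \(\eta_1\) then gives the assertion.
\end{proof}

\subsection{Focusing at supercritical speeds}\label{subsec_focusing}

\begin{proposition}\label{prop_focusing}
Under \eqref{eq_weak_shear}, every supercritical carrier is focusing.
\end{proposition}
\begin{proof}
Let \(s_0=\omega_0/k_0\), and let \(s'\) minimize the quadratic \(\mathfrak d(k_0,\cdot)\). The point \((k_0,s'k_0)\) belongs to \(\mathcal K\setminus\{0\}\), where \(\mathfrak n>0\). With derivatives taken at the carrier, it follows that
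\[
0<\mathscr D_k+s'\mathscr D_\omega=k_0\mathfrak d_k+(s'-s_0)\mathfrak d_s<g_*+2\mathfrak d(k_0,s').
\]
In the last step we used \(k(k\coth kd)'<k\coth kd\) and \(\mathfrak d(k_0,s_0)=0\). Evaluating the minimum of the quadratic turns this inequality into
\[
(U_+-U_-)^2>\frac{g_*}2\sum_i\frac{\tanh(k_0d_i)}{\rho_ik_0}.
\]
Put \(d=\min d_i\). If \(k_0d\le5/2\), then \(\tanh(k_0d_i)/k_0\ge\frac25d\tanh\frac52>d/3\), contrary to \eqref{eq_weak_shear}. Hence \(k_0d_i>5/2\) and \(C_i<1.02\) in both layers. Thus \(C_i^2+2C_i/(k_0d_i)<2\), so \(\mathsf W<0\). Since \(\mathfrak d(0,c)>0\) and \(\mathsf R>0\), we obtain \(\Lambda>0\).
\end{proof}

\section{The linear transmission problem}\label{sec_linear}
From now on the carrier is fixed, admissible and focusing, and \(\eps>0\) is small. We write \(A\lesssim B\) for \(A\le CB\) and \(A\preceq B\) for \(A\le C\eps^{-C}B\), with \(C\) independent of \(\eps\).

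\subsection{Flattening and the symbol}\label{subsec_symbol}
Put \(\Omega_\eps=\Omega+\nu\eps^2\) and
\[
\xi=x-ct,\qquad \tau=-\Omega_\eps t\in\mathbb T=\mathbb R/2\pi\mathbb Z,\qquad
\theta=k_0\xi+\tau=k_0x-(\omega_0+\nu\eps^2)t .
\]
Then \(\partial_x=\partial_\xi\) and \(\partial_t=-c\partial_\xi-\Omega_\eps\partial_\tau\). We parametrize the layers by \(y=z+H_i(\xi,\tau,z)\), with \(z\in I_-=(-d_-,0)\) or \(z\in I_+=(0,d_+)\). Let \(\Phi_i\) be \(\psi_i\) in these coordinates. A \emph{state} is \(u=(H_\pm,\Phi_\pm)\), and a \emph{datum} is \(f=(b_\pm,F_\pm)\), with \(F_i\) vector valued. The operators \(\nabla\), \(\operatorname{div}\) and \(\Delta\) now act in \((\xi,z)\). In each layer define \(N(u)=(b,F)\) by
\begin{gather*}
p_2=\Phi_z/(1+H_z),\qquad p_1=\Phi_\xi-H_\xi p_2,\\
b=\tfrac12(p_2^2-p_1^2)-H_\xi p_1p_2,\qquad
F=\nabla\Phi-\bigl((1+H_z)p_1,\ p_2-H_\xi p_1\bigr).
\end{gather*}
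Here \((p_1,p_2)=(\psi_x,\psi_y)\). The map \(N\) is a convergent power series in \(\nabla u\), of the form \(N_2(u,u)+N_3(u,u,u)+\cdots\) with symmetric multilinear terms.

Let \((\mathsf T,\mathsf X)\) act as \((\partial_t,\partial_x)\) on functions of zero mean in \(\tau\), and as multiplication by \((-c,1)\) on functions independent of \(\tau\). Given a datum \(f\), consider
\begin{equation}\label{eq_linear}
\begin{gathered}
\Delta H_i=0,\qquad\Delta\Phi_i=\operatorname{div}F_i,\qquad H_i=\Phi_i=0\ \text{ on the walls},\\
H_i=\eta,\qquad\Phi_i=m-U_i\eta,\qquad\gamma_i=\Phi_{i,z}-F_{i,2}\quad\text{at }z=0,\\
\mathsf T\eta+\mathsf Xm=0,\qquad
\sum_i\varsigma_i\rho_i\bigl((\mathsf T+U_i\mathsf X)\gamma_i+\mathsf Xb_i|_{z=0}\bigr)+g_*\mathsf X\eta=0 .
\end{gathered}
\end{equation}
The second line also defines \(\eta,m,\gamma_i\). This system is local in \(\xi\). On any interval of \(\xi\) where \(f=N(u)\) and \(u\) is small, it yields a solution of \eqref{eq_euler}; the mean parts of the last line are simply differentiated once in \(\xi\).

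We work in the \emph{symmetric class}. All functions are real; under \((\xi,\tau)\mapsto(-\xi,-\tau)\) the component \(F_{i,1}\) is odd and the others are even. The map \(N\), the solution operator of \eqref{eq_linear} and the even filters used below preserve this class.

For the mode \(e^{\ii(k\xi+n\tau)}\), put \(\kappa=k-nk_0\) and
\begin{gather*}
(\mathfrak k,\mathfrak w)=(k,ck+n\Omega_\eps)\ \text{ if }n\ne0,\qquad
(\mathfrak k,\mathfrak w)=(1,c)\ \text{ if }n=0,\\
D_n(k)=\sum_i\rho_ik\coth(kd_i)(\mathfrak w-U_i\mathfrak k)^2-g_*\mathfrak k^2 .
\end{gather*}
We measure profiles in \(z\), layer by layer, by
\(|v|_{l,k}=\sum_{j\le l}\langle k\rangle^{l-j}\|\partial_z^jv\|_{L^2}\), where \(\langle k\rangle=1+|k|\).
We take \(l=5\) for states and \(l=4\) for data. Norms of symbols refer to these norms. Let \(\Sigma_\eps=\{|\operatorname{Im}k|\le\eps/2\}\).

\begin{lemma}\label{lem_symbol}
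On \(\Sigma_\eps\) the solution operator of \eqref{eq_linear} has the symbol
\begin{equation}\label{eq_symbol}
G_n(k)=G^D(k)+v_n(k)\lambda_n(k)/D_n(k).
\end{equation}
The operator \(G^D\), the state \(v_n\) and the functional \(\lambda_n\) are holomorphic in a fixed strip. The \(\eta\)-component of \(v_n\) is \(\mathfrak k\), and that of \(G^D\) is zero. The zeros of the functions \(D_n\) in \(\Sigma_\eps\) form a finite family \((n_j,k_j)\). They are real and simple, and \(|k_j-n_jk_0|\gtrsim1\). As \(\eps\to0\), the points \((k_j,ck_j+n_j\Omega_\eps)\) tend to the resonant points and their negatives. Moreover,
\begin{gather}
D_1(k_0+\kappa)=\alpha(\kappa^2+\eps^2)\bigl(1+O(|\kappa|+\eps)\bigr)\quad\text{for small }\kappa\in\Sigma_\eps,\label{eq_double}\\
\|G_n(k)\|\lesssim1+\sum_{j:\,n_j=n}\frac1{|k-k_j|}+\frac{\mathbf 1_{|n|=1}}{|\kappa|^2+\eps^2}.\label{eq_G_bound}
\end{gather}
\end{lemma}
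\begin{proof}
Let \(\Phi^D_i\) solve \((\partial_z^2-k^2)\Phi_i^D=\ii kF_{i,1}+\partial_zF_{i,2}\) with zero boundary values, and put \(G^Df=(0,\Phi^D)\). In a narrow fixed strip, the energy estimate and differentiation of the equation give \(|\Phi^D|_{5,k}\lesssim|F|_{4,k}\). Set \(\chi_i=\sinh(k(d_i-|z|))/\sinh(kd_i)\). The kinematic equation says that \((\eta,m)\) is a multiple of \((\mathfrak k,\mathfrak w)\). Since \(\varsigma_i\partial_z\chi_i(0)=k\coth(kd_i)\), the dynamic equation gives \eqref{eq_symbol} with
\begin{gather*}
v_n=\bigl(\mathfrak k\chi_i,(\mathfrak w-U_i\mathfrak k)\chi_i\bigr)_{i=\pm},\\
\lambda_nf=\sum_i\varsigma_i\rho_i\bigl(\mathfrak kb_i-(\mathfrak w-U_i\mathfrak k)(\Phi^D_{i,z}-F_{i,2})\bigr)\big|_{z=0}.
\end{gather*}
We have \(|\chi_i|_{5,k}\lesssim\langle k\rangle^{9/2}\) and the trace bound \(|v(0)|\lesssim\langle k\rangle^{-7/2}|v|_{4,k}\). Hence
\(\|v_n\lambda_n\|\lesssim\langle k\rangle(|\mathfrak k|^2+|\mathfrak w|^2)\).

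The matching lower bound
\begin{equation}\label{eq_elliptic}
|D_n(k)|\gtrsim\langle k\rangle(|\mathfrak k|^2+|\mathfrak w|^2)
\end{equation}
holds when \(|n|+|k|\) is large. Indeed, the real quadratic form \(\sum_i\rho_i(\mathfrak w-U_i\mathfrak k)^2\) is positive definite because \(U_+\ne U_-\). For large \(|k|\) we have \(k\coth(kd_i)=|\operatorname{Re}k|+O(1)\), and the imaginary parts of \(\mathfrak k,\mathfrak w\) are bounded. For bounded \(k\) and large \(|n|\), the term \(n^2\Omega_\eps^2\sum_i\rho_ik\coth(kd_i)\) dominates, and its real part is positive in a narrow strip.

It remains to consider a compact set of \((n,k)\). Set \(\eps=0\). Then \(D_{-n}(-k)=D_n(k)\) and \(D_n(0)\ne0\), while \(D_n(k)=\mathfrak k^2k^{-1}\mathscr D(k,ck+n\Omega)\) for \(k>0\). By \cref{prop_resonances}, the real zeros are the double zeros \(\pm(1,k_0)\) and simple zeros at the resonant points and their negatives. A resonant point has \(k>0\) and \(n\le0\), so \(k-nk_0>0\). We narrow the strip to exclude nonreal zeros. For small \(\eps\) the simple zeros remain real and simple. By \eqref{eq_carrier},
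\[
D_1(k_0+\kappa)=\alpha(\kappa^2+\eps^2)+O(|\kappa|^3+\eps^2|\kappa|+\eps^4).
\]
Since \(|\kappa^2+\eps^2|\gtrsim|\kappa|^2+\eps^2\) on \(\Sigma_\eps\), this proves \eqref{eq_double} and \eqref{eq_G_bound}.
\end{proof}

We write the residue of \(G_{n_j}\) at \(k_j\) as \(e_j\ell_j\). Here \(e_j\) is the multiple of \(v_{n_j}(k_j)\) with \(\eta\)-component one, and \(\ell_j\) is a bounded functional. The wave \(e^{\ii(k_j\xi+n_j\tau)}e_j\) solves \eqref{eq_linear} with \(f=0\).

\subsection{Function spaces}\label{subsec_spaces}
Fix \(r\in(0,1/2]\) such that \(|k_j-n_jk_0|\ge6r\) for all \(j\) and all small \(\eps\). Put
\[
\delta=e^{-r^2/\eps}.
\]

\begin{definition}\label{def_spaces}
For parameters \((p,h,\beta)\) consider the norm
\[
\sum_{\beta'\in\{-\beta,0,\beta\}}\Bigl\|\langle n\rangle^4e^{h|k-nk_0|}\,\bigl|\widehat{(e^{\beta'\xi}u)}_n(k)\bigr|_{l,k}\Bigr\|_{L^p(\mathbb Z\times\mathbb R)} .
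\]
The choices
\[
(p,h,\beta)=(1,r/\eps,\eps/2),\qquad(2,0,\eps/4),\qquad(2,r/\eps,\eps/4)
\]
define spaces \(X_1,X_2,X_3\) of symmetric states and \(Y_1,Y_2,Y_3\) of symmetric data. We write \(\|\cdot\|_{(\xi)}\) for the layerwise norm of \(H^4(\mathbb T;H^l((\xi-1,\xi+1)\times I_\pm))\). Its supremum over \(\xi\) defines \(X_{\rm b}\) and \(Y_{\rm b}\).
\end{definition}
The local norm of a state controls its \(C^3\) norm. The weight in \(k-nk_0\) expresses analyticity of the envelope.

\begin{lemma}\label{lem_spaces}
The following estimates hold uniformly in \(\eps\).
\begin{enumerate}
\item For scalar components, \(\|ff'\|_{Y_j}\lesssim\|f\|_{Y_1}\|f'\|_{Y_j}\), \(j=1,2,3\). The local norms are algebra norms.
\item We have \(\|u\|_{(\xi)}\lesssim e^{-\eps|\xi|/2}\|u\|_{X_1}\), and \(\|u\|_{X_2}^2\) is comparable to \(\int e^{\eps|\xi|/2}\|u\|_{(\xi)}^2d\xi\). The same holds for data.
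\item A symbol that is holomorphic near \(\Sigma_\eps\) and bounded there by \(M\) defines an operator \(\mathcal G:Y_j\to X_j\) of norm \(O(M)\). It satisfies
\begin{equation}\label{eq_kernel}
\|\mathcal Gf\|_{(\xi)}\lesssim M\int e^{-\eps|\xi-s|/2}\|f\|_{(s)}\,ds,
\end{equation}
and thereby extends to an operator \(Y_{\rm b}\to X_{\rm b}\).
\end{enumerate}
\end{lemma}
\begin{proof}
The Leibniz rule and the embedding \(H^1(I_\pm)\subset L^\infty\) give \(|vv'|_{l,k+k'}\lesssim|v|_{l,k}|v'|_{l,k'}\). The remaining weights are submultiplicative up to a constant, so Young's inequality proves (1). Applying it to the product of \(e^{\pm\eps\xi/2}u\) with a smooth bump proves the first part of (2). The second part is Plancherel's theorem. For (3), conjugation by \(e^{\beta'\xi}\) replaces \(k\) by \(k+\ii\beta'\) in the symbol. To obtain \eqref{eq_kernel}, decompose \(f\) by a partition of unity at unit scale and apply the \(L^2\) bound with \(\beta'=\pm\eps/2\) to each piece.
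\end{proof}

In particular, \(N\) is analytic from a ball of fixed radius in \(X_1\) into \(Y_1\). Its derivative acts from \(X_j\) to \(Y_j\) for each \(j\), with uniform bounds on the power series.

\subsection{Removal of the resonant poles}\label{subsec_filter}
Let
\[
\phi(s)=\int_{-r}^re^{-(s-s')^2/\eps}ds'\Big/\int_{-r}^re^{-s'^2/\eps}ds' .
\]
This function is even and entire, and \(\phi(0)=1\). On \(\Sigma_\eps\) we have \(|\phi(s)|\lesssim\exp(-(|\operatorname{Re}s|-r)_+^2/\eps)\), and \(\phi''\) is uniformly bounded for \(|s|\le r/2\). Since \(y_+^2/2\ge ry-r^2/2\), it follows that for every fixed \(M\)
\begin{equation}\label{eq_filter}
|1-\phi(s)|\lesssim|s|^2,\qquad
\langle s\rangle^M|\phi(s)|\lesssim\min\{1,\delta^{-2}e^{-r|\operatorname{Re}s|/\eps}\}\qquad(s\in\Sigma_\eps).
\end{equation}
Define
\begin{equation}\label{eq_Gtilde}
\widetilde G_n(k)=G_n(k)-\sum_{j:\,n_j=n}\frac{\phi(k-k_j)}{k-k_j}\,e_j\ell_j .
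\end{equation}
This symbol is holomorphic near \(\Sigma_\eps\) and satisfies \eqref{eq_G_bound} without the sum over \(j\). For a supercritical carrier, \(\widetilde G=G\).

The removed poles are carried by amplitudes \(a=(a_j(\xi))\). We require \(a_j(-\xi)=\overline{a_j(\xi)}\), and that the amplitudes of \(\pm(n_j,k_j)\) be conjugate. Let \([a]_\xi\) be the sum of the moduli of their derivatives of orders \(0,\dots,5\) at \(\xi\). Let \(\mathcal V\) be the real Banach space with norm \(\sup_\xi[a]_\xi\). With \(D_\xi=-\ii\partial_\xi\), and with \(f_n\) the \(n\)th Fourier coefficient in \(\tau\), put
\begin{gather*}
(Bf)_j=\phi(D_\xi-k_j)\ell_jf_{n_j},\qquad
(Va)_j(\xi)=\ii\int_0^\xi e^{\ii k_j(\xi-s)}a_j(s)\,ds,\\
Ea=\sum_ja_j(\xi)e^{\ii n_j\tau}e_j .
\end{gather*}
Note that \((D_\xi-k_j)(Va)_j=a_j\).

\begin{lemma}\label{lem_right_inverse}
For \(f\in Y_2\), the state \(\widetilde Gf+EVBf\) solves \eqref{eq_linear}. For \(f\in Y_{\rm b}\),
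\begin{equation}\label{eq_VB}
[Bf]_\xi\lesssim\int e^{-\sqrt\eps|\xi-s|}\|f\|_{(s)}ds,\qquad
[VBf]_\xi\lesssim\int e^{-\sqrt\eps\dist(s,[0,\xi])}\|f\|_{(s)}ds .
\end{equation}
The first estimate also holds for derivatives of every higher order. In addition,
\begin{equation}\label{eq_VB_small}
\|VBf\|_{\mathcal V}\lesssim\eps^{-1/2}\|f\|_{Y_2},\qquad
\|VBf\|_{\mathcal V}\preceq\delta^4\|f\|_{Y_j}\quad(j=1,3),
\end{equation}
and \(VB:Y_2\to\mathcal V\) is compact.
\end{lemma}
\begin{proof}
Inverting \(G_n(k)\widehat f_n(k)\) along \(\operatorname{Im}k=-\eps/4\) gives a solution of \eqref{eq_linear}. By \eqref{eq_Gtilde} it has the form \(\widetilde Gf+Ea\) with \((D_\xi-k_j)a_j=(Bf)_j\). Thus \(a_j-(VBf)_j\) is a multiple of \(e^{\ii k_j\xi}\), which contributes a homogeneous solution. This proves the first assertion.

Up to a bounded factor, the convolution kernel of \(\phi(D_\xi)\) is
\[
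\varkappa(\xi)=e^{-\eps\xi^2/4}\sin(r\xi)/(\pi\xi).
\]
It and each of its derivatives are \(O(e^{-\sqrt\eps|\xi|})\), which gives the estimate for \(Bf\). The kernel of \(VB\) is \(\ii e^{\ii k_j(\xi-s)}\int_{-s}^{\xi-s}\varkappa\), composed with \(\ell_j\). The sine integral is bounded, so the second mean value theorem bounds this integral by \(Ce^{-\eps\dist(s,[0,\xi])^2/4}\). Derivatives of \(VBf\) are recovered from its differential equation. This proves \eqref{eq_VB}. The Cauchy--Schwarz inequality then gives the first bound in \eqref{eq_VB_small}.

By \eqref{eq_filter} and the choice of \(r\),
\[
\langle k\rangle^M|\phi(k-k_j)|\,e^{-r|\operatorname{Re}k-n_jk_0|/\eps}\lesssim\delta^4\qquad(k\in\Sigma_\eps).
\]
Fourier inversion gives \([Bf]_\xi\lesssim\delta^4e^{-\eps|\xi|/4}\|f\|_{Y_j}\) for \(j=1,3\). Integration proves the second bound. Finally, on a bounded subset of \(Y_2\), every derivative of \(Bf\) decays exponentially and uniformly. Hence \(e^{-\ii k_j\xi}(VBf)_j\) approaches constants uniformly as \(\xi\to\pm\infty\). Compactness follows from the Arzel\`a--Ascoli theorem.
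\end{proof}

\section{The localized core and exact breathers}\label{sec_core}
We now solve the equation from which the resonant poles have been removed. For a supercritical carrier this is the full problem.

\begin{proposition}\label{prop_core}
There is \(u_0\in X_1\) with \(u_0=\widetilde GN(u_0)\) and \(\|u_0\|_{X_1}\lesssim\eps\). Its \(\eta\)-component satisfies \eqref{eq_main} without the term \(e^{-\mu/\eps}\). Write \(N'=N'(u_0)\). The operator \(I-N'\widetilde G\) has an inverse \(\widetilde S=I+S_1+S_2\) on \(Y_2\), where
\begin{equation}\label{eq_S_bounds}
\|S_1\|_{Y_2\to Y_2}\lesssim\eps,\qquad
\|S_2\|_{Y_2\to Y_2}\lesssim\eps^{-1},\qquad
\|S_2\|_{Y_2\to Y_3}\lesssim\eps^{-1}\delta^{-2}.
\end{equation}
\end{proposition}
\begin{proof}
We split off the nearly singular part of \(\widetilde G\) and reduce to an equation for the envelope. Its limit is the stationary NLS equation.

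\smallskip\noindent\textit{Step 1. The envelope equation.}\enspace
Let \(\mathcal A_1\) and \(\mathcal A_2\) consist of functions \(A(X)\) with \(A(-X)=\overline{A(X)}\), normed by
\[
\sum_{\beta'\in\{-\beta,0,\beta\}}\bigl\|\langle K\rangle e^{h|K|}\widehat{e^{\beta'X}A}(K)\bigr\|_{L^p},\qquad
(p,h,\beta)=(1,r,\tfrac12),\ (2,0,\tfrac14).
\]
We multiply the second norm by \(\eps^{-1/2}\), to match the scaling of \(X_2\). Let \(\varrho\) be \(1/D_1\) minus its principal parts at the simple real zeros. With all symbols evaluated at \(k=D_\xi\), define
\begin{align*}
\mathcal PA&=2\operatorname{Re}\bigl(\phi(k-k_0)v_1(k)[A(\eps\xi)e^{\ii\theta}]\bigr),\\
(\mathcal Rf)(\eps\xi)e^{\ii k_0\xi}&=\eps^2\phi(k-k_0)\varrho(k)\lambda_1(k)f_1 .
\end{align*}
By \eqref{eq_double} and \eqref{eq_filter}, the operators
\[
\mathcal P:\mathcal A_j\to X_j,\qquad\mathcal R:Y_j\to\mathcal A_j\qquad(j=1,2)
\]
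are uniformly bounded, and \(\|\mathcal P\|_{\mathcal A_2\to X_3}\lesssim\delta^{-2}\). Since \(1-\phi(\kappa)^2=O(|\kappa|^2)\), the symbol of
\(G^\flat=\widetilde G-\eps^{-2}\mathcal P\mathcal R\)
is uniformly bounded. It suffices to find \(u=\eps\mathcal PA+u^\flat\) with
\[
u^\flat=G^\flat N(\eps\mathcal PA+u^\flat),\qquad A=\eps^{-3}\mathcal RN(\eps\mathcal PA+u^\flat).
\]
For \(A\) in a fixed ball of \(\mathcal A_1\), the first equation is a contraction. Its solution is \(u^\flat=\eps^2G^\flat N_2(\mathcal PA,\mathcal PA)+O(\eps^3)\). The second equation becomes \(A=\mathcal M_\eps(A)\). The quadratic term contains only the harmonics \(0,\pm2\), so \(\mathcal R\) annihilates it. Therefore
\begin{equation}\label{eq_cubic}
\mathcal M_\eps(A)=\mathcal R\bigl(2N_2(\mathcal PA,G^\flat N_2(\mathcal PA,\mathcal PA))+N_3(\mathcal PA,\mathcal PA,\mathcal PA)\bigr)+O(\eps).
\end{equation}
With \(S=(I-N'(u)G^\flat)^{-1}\), defined by its Neumann series, the derivative is
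\begin{equation}\label{eq_M_derivative}
\mathcal M_\eps'(A)=\eps^{-2}\mathcal RSN'(u)\mathcal P .
\end{equation}
It acts on both \(\mathcal A_1\) and \(\mathcal A_2\). By \cref{lem_spaces}(1) and the same cancellation, it differs from the derivative of the cubic term in \eqref{eq_cubic} by \(O(\eps)\) on either space.

\smallskip\noindent\textit{Step 2. The limit equation.}\enspace
In Fourier variables, the cubic term is the convolution of \(\widehat A(K_1)\), \(\widehat A(K_2)\) and \(\widehat{\overline A}(K_3)\) with a multiplier
\[
t_\eps(K_1,K_2,K_3)/(1+K^2),\qquad K=K_1+K_2+K_3 .
\]
We allow one \(K_l\) to have imaginary part of modulus at most \(1/2\). The function \(t_\eps\) is uniformly bounded. For \(n=0,\pm2\) and \(k\) near \(nk_0\), the symbol \(G_n\) is analytic in \((k,\eps^2)\) and differs from that of \(G^\flat\) by \(O(\delta)\). Together with \eqref{eq_double} and \eqref{eq_filter}, this gives
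\[
|t_\eps-\Gamma|\lesssim\eps(1+|K_1|+|K_2|+|K_3|).
\]
Here \(\Gamma\) is computed at \(\eps=0\), with \(w=2v_1(k_0)\cos\theta\), as
\begin{equation}\label{eq_Gamma}
\Gamma=\alpha^{-1}\lambda_1(k_0)\av\Bigl(e^{-\ii\theta}\bigl(2N_2(w,GN_2(w,w))+N_3(w,w,w)\bigr)\Bigr).
\end{equation}
The weights \(\langle K_l\rangle\) absorb the growing factor, and \((1+K^2)^{-1}\) absorbs the weight \(\langle K\rangle\). Put \(\mathcal M_0(A)=\Gamma(1-\partial_X^2)^{-1}(|A|^2A)\). By Young's inequality, on bounded subsets of \(\mathcal A_1\),
\begin{equation}\label{eq_M_limit}
\|\mathcal M_\eps(A)-\mathcal M_0(A)\|_{\mathcal A_1}+\sum_{j=1,2}\|\mathcal M_\eps'(A)-\mathcal M_0'(A)\|_{\mathcal A_j\to\mathcal A_j}\lesssim\eps .
\end{equation}

\smallskip\noindent\textit{Step 3. The value of \(\Gamma\).}\enspace
Consider \eqref{eq_linear} with \(f=N(u)\) for symmetric functions of \(\theta\) and \(z\) alone. Replace \(\Omega_\eps\) by \(\omega-ck_0\), with \(\omega\) near \(\omega_0\). Only the modes \((n,nk_0)\) occur, and \(G_n(nk_0)\) is uniformly bounded for \(|n|\ne1\). Lyapunov--Schmidt reduction gives \(u=2Av_1(k_0)\cos\theta+O(A^2)\) for small real \(A\), where the quadratic correction has harmonics \(0,\pm2\). By \eqref{eq_Gamma}, the reduced equation divided by \(A\) is
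\[
k_0^2\,\mathfrak d(k_0,\omega/k_0)=D_1(k_0)=A^2\bigl(\alpha\Gamma+O(|A|+|\omega-\omega_0|)\bigr).
\]
Since \(\mathscr D_\omega\ne0\), it has a solution \(\omega=\omega_0+O(A^2)\). The mean parts of \eqref{eq_linear} are exactly \eqref{eq_mean_conditions}. We may therefore apply \cref{lem_stokes} with \(\eta_1=2k_0A\), and we obtain
\[
\Gamma=4k_0^4\Lambda/\alpha>0 .
\]

\smallskip\noindent\textit{Step 4. Persistence of the soliton.}\enspace
The function \(A_*=\sqrt{2/\Gamma}\sech X\) belongs to \(\mathcal A_1\) and is fixed by \(\mathcal M_0\). The operator \(\mathcal M_0'(A_*)\) is compact on \(\mathcal A_1\) and \(\mathcal A_2\) by the Kolmogorov--Riesz criterion. Indeed, in Fourier variables it consists of convolution with a smooth function that is \(O(e^{-|K|})\) together with its derivative, followed by multiplication by \((1+K^2)^{-1}\).

An element of the kernel of \(I-\mathcal M_0'(A_*)\) has an even real part annihilated by \(1-\partial_X^2-6\sech^2X\) and an odd imaginary part annihilated by \(1-\partial_X^2-2\sech^2X\). The \(L^2\) kernels of these operators are spanned by \((\sech X)'\) and \(\sech X\), which have the opposite parities. Thus \(I-\mathcal M_0'(A_*)\) is invertible on both spaces. By \eqref{eq_M_limit} and the contraction principle, \(\mathcal M_\eps\) has a fixed point \(A_\eps=A_*+O(\eps)\) in \(\mathcal A_1\). Moreover, \((I-\mathcal M_\eps'(A_\eps))^{-1}\) is uniformly bounded on \(\mathcal A_2\).

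The corresponding state is \(u_0=\eps\mathcal PA_*+O(\eps^2)\) in \(X_1\). By \cref{lem_spaces}(2), its \(\eta\)-component is \(2\eps k_0A_*(\eps\xi)\cos\theta+O(\eps^2e^{-\eps|\xi|/2})\). The amplitude \(2k_0\sqrt{2/\Gamma}\) equals \(k_0^{-1}\sqrt{2\alpha/\Lambda}\), as required. Finally, \(I-N'\widetilde G=S^{-1}(I-\eps^{-2}SN'\mathcal P\mathcal R)\). By \eqref{eq_M_derivative} its inverse is \(I+S_1+S_2\), with
\[
S_1=S-I,\qquad S_2=\eps^{-2}SN'\mathcal P\bigl(I-\mathcal M_\eps'(A_\eps)\bigr)^{-1}\mathcal RS .
\]
Since \(\|N'\|_{X_j\to Y_j}\lesssim\eps\) for every \(j\), the bounds on \(\mathcal P\) give \eqref{eq_S_bounds}.
\end{proof}

\begin{proof}[Proof of \cref{thm_breathers}, and of \cref{thm_groups} for supercritical carriers]
There are no resonant points, so \(u_0=GN(u_0)\). Hence \(u_0\) solves \eqref{eq_linear} with \(f=N(u_0)\) on the whole line and yields a solution of \eqref{eq_euler}. The estimates follow from \cref{prop_core} and \cref{lem_spaces}(2). Existence and uniqueness of the carrier with a given supercritical speed were shown after \eqref{eq_support}. Under \eqref{eq_weak_shear} it is focusing by \cref{prop_focusing}.
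\end{proof}

\section{Flux conservation and continuation to the whole line}\label{sec_global}
In this section the carrier is subcritical. The core excites the resonant waves at an exponentially small level. We show that their interactions cannot accumulate over large distances.

\subsection{A definite conserved flux}\label{subsec_flux}
Take \(s_*\) from \cref{prop_resonances} and put \(\mathsf Z=\partial_t+s_*\partial_x\). In physical variables define
\begin{gather*}
\mathfrak m=\sum_i\varsigma_i\rho_i\gamma_i,\qquad
\mathfrak b=\sum_i\varsigma_i\rho_i(U_i\gamma_i+b_i)+g_*\eta,\qquad
\zeta=m-s_*\eta,\\
\mathcal L=\frac12\sum_i\rho_i\int|\nabla\psi_i|^2dy-\frac{g_*}2\eta^2,\qquad
\mathcal I=\sum_i\rho_i\int\psi_{i,x}\,\mathsf Z\psi_i\,dy .
\end{gather*}
The flux is the following average over \(\tau\) at fixed \(\xi\):
\[
\mathcal J(\xi)=\av\bigl((\mathfrak b-c\,\mathfrak m)\zeta+(c-s_*)\mathcal L+\mathcal I\bigr).
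\]
It depends smoothly on the state and its first derivatives on the cross section at \(\xi\). It equals a quadratic form \(\mathcal J_2\) up to a cubic remainder.

\begin{proposition}\label{prop_flux}
The flux \(\mathcal J\) is constant on every interval of \(\xi\) on which \eqref{eq_euler} holds. For the real linear solution \(\sum_ja_je^{\ii(k_j\xi+n_j\tau)}e_j\) with constant amplitudes,
\begin{equation}\label{eq_flux_quadratic}
\mathcal J_2=-\sum_{j:\,k_j>0}\frac{(\omega_j-s_*k_j)(\mathscr D_k+c\mathscr D_\omega)(k_j,\omega_j)}{k_j}\,|a_j|^2,
\end{equation}
where \(\omega_j=ck_j+n_j\Omega_\eps\). This form is definite, uniformly for small \(\eps\).
\end{proposition}
\begin{proof}
Since \(\psi_i\) is harmonic and \(\mathsf Z\psi_i\) vanishes on the wall,
\[
\int\nabla\psi_i\cdot\nabla\mathsf Z\psi_i\,dy=\partial_x\int\psi_{i,x}\mathsf Z\psi_i\,dy+\varsigma_i\gamma_i\bigl(\mathsf Zm-(U_i+\psi_{i,y})\mathsf Z\eta\bigr).
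\]
On the interface \(\frac12|\nabla\psi_i|^2-\gamma_i\psi_{i,y}=-b_i\). Hence
\(\mathsf Z\mathcal L=\mathcal I_x+\mathfrak m\,\mathsf Zm-\mathfrak b\,\mathsf Z\eta\).
The kinematic equation gives \(\mathsf Zm=\zeta_t\) and \(\mathsf Z\eta=-\zeta_x\). The dynamic equation is \(\mathfrak m_t+\mathfrak b_x=0\). Therefore
\[
\partial_t(\mathfrak m\zeta-\mathcal L)+\partial_x(\mathfrak b\zeta-s_*\mathcal L+\mathcal I)=0 .
\]
Averaging in \(\tau\) gives \(\mathcal J'=0\). The same calculation for the linearized equations shows that \(\mathcal J_2\) is constant on linear solutions. We may thus average \(\mathcal J_2\) in \(\xi\) as well, and all cross terms disappear.

It remains to treat one wave \(\eta=2\operatorname{Re}(ae^{\ii(kx-\omega t)})\) with \(k>0\) and \(\mathscr D(k,\omega)=0\). Put \(w_i=\omega-U_ik\). Then \(m=\omega\eta/k\), \(\psi_i=w_i\chi_i\eta/k\) and \(\mathfrak b=\omega\mathfrak m/k\). The phase averages are
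\begin{gather*}
\av\mathcal L=0,\qquad
\av(\mathfrak m\zeta)=|a|^2\,\frac{\omega-s_*k}k\,\mathscr D_\omega,\\
\av\mathcal I=-|a|^2\,\frac{\omega-s_*k}{k^2}\sum_i\rho_iw_i^2\,\partial_k\bigl(k\coth(kd_i)\bigr).
\end{gather*}
For the last one we used \(\int\chi_i^2\,dy=(2k)^{-1}\partial_k(k\coth(kd_i))\). On \(\mathscr D=0\), the last sum equals \(k\mathscr D_k+\omega\mathscr D_\omega\). Adding the terms gives \eqref{eq_flux_quadratic}. Definiteness follows from \cref{prop_resonances} and continuity in \(\eps\).
\end{proof}

\subsection{Resonant waves in the core}\label{subsec_amplitudes}
Put \(Q(v)=N(u_0+v)-N(u_0)-N'v\). For small \(v\), \cref{lem_spaces} gives
\begin{equation}\label{eq_local}
\|N'v\|_{(\xi)}\lesssim\eps e^{-\eps|\xi|/2}\|v\|_{(\xi)},\qquad
\|Q(v)\|_{(\xi)}\lesssim\|v\|_{(\xi)}^2,
\end{equation}
together with the corresponding Lipschitz bound for \(Q\). In particular, \(\|N'\|_{X_{\rm b}\to Y_2}\lesssim\eps^{1/2}\). The core has size \(\eps\) and length \(\eps^{-1}\), so it may couple the resonant waves at order one. The next lemma uses the Volterra structure of this coupling.

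\begin{lemma}\label{lem_volterra}
The operator \(T=VB\widetilde SN'E\) is compact on \(\mathcal V\), and \((I-T)^{-1}\) exists and is uniformly bounded.
\end{lemma}
\begin{proof}
Compactness follows from \cref{lem_right_inverse}. Put \(T_0=VBN'E\). By \eqref{eq_VB_small} and \eqref{eq_S_bounds},
\[
\|VBS_1N'E\|\lesssim\eps^{-1/2}\,\eps\,\eps^{1/2}=\eps,\qquad
\|VBS_2N'E\|\preceq\delta^4\delta^{-2}.
\]
Thus \(\|T-T_0\|\lesssim\eps\). For a constant \(\Theta\ge1\) define
\[
w(\xi)=\exp\Bigl(\Theta\int_0^{|\xi|}\eps e^{-\eps s/2}ds\Bigr),\qquad
\|a\|_w=\sup_\xi[a]_\xi/w(\xi).
\]
Since \(1\le w\le e^{2\Theta}\), this norm is equivalent to that of \(\mathcal V\), uniformly in \(\eps\). Suppose \(\Theta\sqrt\eps\le1/2\). By \eqref{eq_VB} and \eqref{eq_local}, with constants independent of \(\Theta\),
\[
[T_0a]_\xi\lesssim\|a\|_w\int e^{-\sqrt\eps\dist(s,[0,\xi])}\,\eps e^{-\eps|s|/2}w(s)\,ds
\lesssim(\Theta^{-1}+\sqrt\eps)\,w(\xi)\|a\|_w .
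\]
On \([0,\xi]\) the integrand is \(|w'|/\Theta\). Outside that interval we used \(w(s)\le w(\xi)e^{\Theta\eps\dist(s,[0,\xi])}\). We first take \(\Theta\) large and then \(\eps\) small. The operator norm of \(T\) for \(\|\cdot\|_w\) is then at most \(1/2\).
\end{proof}

\subsection{The global solution}\label{subsec_continuation}

\begin{proof}[Proof of \cref{thm_groups} for subcritical carriers]
We switch on the remainder \(Q\) in a growing interval. The flux bounds the amplitudes independently of the length of this interval, and degree theory gives a solution for every length.

\smallskip\noindent\textit{Step 1. The truncated problem.}\enspace
Choose a smooth \(\vartheta\) equal to one on \((-\infty,0]\) and to zero on \([1,\infty)\). For \(L\ge-1\) put \(\vartheta_L(\xi)=\vartheta(\xi-L)\vartheta(-\xi-L)\). Then \(\vartheta_{-1}=0\), and \(\vartheta_L=1\) for \(|\xi|\le L\). All constants in \(\lesssim\) and \(\preceq\) below are independent of \(L\). Given \(a\in\mathcal V\) with \(\|a\|_{\mathcal V}\le\delta\), consider
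\begin{equation}\label{eq_truncated}
v=Ea+\widetilde G(f+q),\qquad q=\vartheta_LQ(v),\qquad f=\widetilde SN'(Ea+\widetilde Gq).
\end{equation}
Every linear operator here has norm \(\preceq1\). The right-hand side is therefore a contraction in \(v\) on the ball of radius \(\delta^{1/2}\eps^{M}\) in \(X_{\rm b}\), for a large fixed \(M\). Its fixed point depends continuously on \((a,L)\) and satisfies
\begin{equation}\label{eq_v_bounds}
\|v\|_{X_{\rm b}}+\|f\|_{Y_2}\preceq\delta,\qquad\|q\|_{Y_{\rm b}}\preceq\delta^2 .
\end{equation}
The definition of \(\widetilde S\) gives \(f=N'v\). Set
\[
\mathcal T_L(a)=VB\bigl(N(u_0)+f+q\bigr).
\]
For bounded \(L\), the argument of \(VB\) is continuous and bounded in \(Y_2\). Hence \(\mathcal T_L\) is a compact homotopy on the closed ball of radius \(\delta\) in \(\mathcal V\).

Suppose \(a=\mathcal T_L(a)\). Then \(u=u_0+v\) satisfies
\[
u=(\widetilde G+EVB)\bigl(N(u_0)+f+q\bigr).
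\]
The datum equals \(N(u)\) for \(|\xi|\le L\). By \cref{lem_right_inverse}, \(u\) yields a solution of \eqref{eq_euler} in that region. We claim that every fixed point in the ball satisfies
\begin{equation}\label{eq_apriori}
\|a\|_{\mathcal V}\preceq\delta^{3/2}.
\end{equation}

\smallskip\noindent\textit{Step 2. The estimate near the core.}\enspace
Let \(a^\sharp=VBq\). It belongs to \(\mathcal V\) because \(q\) has compact support. By \eqref{eq_VB}, \([a^\sharp]_\xi\preceq\delta^2\langle\xi\rangle\). The exponential factor in \eqref{eq_local} then gives \(\|N'Ea^\sharp\|_{Y_2}\preceq\delta^2\). The fixed point equation reads
\[
(I-T)(a-a^\sharp)=Ta^\sharp+VBN(u_0)+VB\widetilde SN'\widetilde Gq .
\]
Each term on the right has norm \(\preceq\delta^2\); for the middle term use \eqref{eq_VB_small} and \(N(u_0)\in Y_1\). By \cref{lem_volterra},
\begin{equation}\label{eq_near}
[a]_\xi\preceq\delta^2\qquad\text{for }|\xi|\le\xi_0:=\eps^{-3}.
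\end{equation}

\smallskip\noindent\textit{Step 3. The estimate in the far field.}\enspace
By symmetry we may take \(\xi\ge\xi_0\). Estimates \eqref{eq_kernel} and \eqref{eq_VB} give
\[
\|u_0\|_{(\xi)}+\|\widetilde Gf\|_{(\xi)}+[B(N(u_0)+f)]_\xi\preceq e^{-\eps\xi/4}.
\]
Since \(e^{-\eps\xi_0/4}\le\delta^2\), we conclude from \eqref{eq_v_bounds} that
\begin{equation}\label{eq_far}
\|u-Ea\|_{(\xi)}\preceq\delta^2,\qquad
\sum_j[(D_\xi-k_j)a_j]_\xi\preceq e^{-\eps\xi/4}+\delta^2e^{-\sqrt\eps(\xi-L)_+}\preceq\delta^2 .
\end{equation}
Compare \(u\) with the linear solution whose amplitudes agree with \(a\) at \(\xi\). On the cross section at \(\xi\), the two states and their first derivatives differ by \(\preceq\delta^2\), and both have size \(\preceq\delta\). Thus \(\mathcal J(\xi)\) differs from the form \eqref{eq_flux_quadratic}, evaluated at \(a(\xi)\), by \(\preceq\delta^3\).

By \eqref{eq_near}, \(|\mathcal J(\xi_0)|\preceq\delta^3\). If \(L>\xi_0\), the flux is constant on \([\xi_0,L]\). Its definiteness gives \(|a(\xi)|^2\preceq\delta^3\) throughout that interval. Beyond \(\max\{L,\xi_0\}\), we integrate the middle bound in the second part of \eqref{eq_far}. It shows that each \(|a_j|\) changes by \(\preceq\delta^2\) in total. The same estimate controls the derivatives of \(a\). This proves \eqref{eq_apriori}.

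\smallskip\noindent\textit{Step 4. Continuation.}\enspace
For small \(\eps\), \eqref{eq_apriori} excludes fixed points with \(\|a\|_{\mathcal V}=\delta\). At \(L=-1\) the map is \(a\mapsto Ta+VBN(u_0)\). By \cref{lem_volterra} it has one fixed point, of norm \(\preceq\delta^4\), and the Leray--Schauder degree of \(I-\mathcal T_{-1}\) on the ball is \(\pm1\). Homotopy invariance gives a fixed point for every \(L\).

The corresponding states \(v_L\) satisfy \eqref{eq_v_bounds}. Along a sequence \(L\to\infty\) they converge locally in \(C^3\) to a symmetric state \(v\) with \(\|v\|_{X_{\rm b}}\preceq\delta\). Then \(u_0+v\) yields a solution of \eqref{eq_euler} on the whole line. \Cref{prop_core} gives the asserted estimates, with \(\mu=r^2/2\).
\end{proof}

\begin{proof}[Proof of \cref{cor_air}]
Set \(\rho_+=0\) in \eqref{eq_dispersion} and \eqref{eq_Lambda}, and drop the lower-layer index. For each \(k\) there are two simple roots, given by \(\sigma^2kC=g\). Their relative group velocities \(c_g=c-U=\frac\sigma2(1+kd(C^2-1)/C)\) satisfy \(c_g^2<gd\). Substitution gives
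\[
\frac{\Lambda}{\rho gk^2}=\frac{9C^4-10C^2+9}8-\frac C{kd}\Bigl(1+\frac{(2c_g-\sigma/2)^2}{gd-c_g^2}\Bigr).
\]
This is Whitham's coefficient, whose positivity defines the Benjamin--Feir range \cite[Chapter~16]{Whi}. On the fixed compact interval the two roots and \(\Lambda\) depend continuously on \(\rho_+\). For small \(\rho_+>0\), condition \eqref{eq_shear} holds, both roots are subcritical carriers, and \(\Lambda>0\). By \cref{subsec_convex}, all but countably many of these carriers are admissible.
\end{proof}

\end{document}
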